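\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz-cd}
\usepackage[hidelinks]{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}
\newtheorem{notation}[thm]{Notation}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\SK}{\mathbb{S}_{K(n)}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
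\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\aff}{\mathrm{aff}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Drinfeld's symmetric space and cardinalities\\ in the $K(n)$-local sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, at an odd prime $p$, the semiadditive cardinality of $BC_p$ in the $K(n)$-local sphere is a $p$-adic integer if and only if $n<p$. At the prime $2$ it is not a $p$-adic integer at any height, except possibly height $2$. As an application, we obtain torsion elements of $\pi_0\SK$ whose orders, for a fixed odd prime, grow at least exponentially with $n$.
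\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let a finite group $G$ act trivially on $\QQ$. The norm from coinvariants to invariants is multiplication by $|G|$, so its inverse is the number $1/|G|$, which one regards as the size of the groupoid $BG$. This way of measuring size is available wherever norm maps are invertible.

Fix a prime $p$ and a height $n\geq 1$. Hopkins and Lurie \cite{HL} proved that in the $\infty$-category $\Sp_{K(n)}$ of $K(n)$-local spectra, the norm map from the colimit to the limit of a diagram indexed by a $\pi$-finite space is invertible. Every $\pi$-finite space therefore has a size in the ring $\pi_0\SK$. This paper asks when the size of $BC_p$ is still a number.

\subsection{Chromatic cardinalities}

\begin{defn}[\cite{HL,CSY2}]
The \emph{cardinality} $|A|\in\pi_0\SK$ of a $\pi$-finite space $A$ is the composite
\[
\SK\longrightarrow \SK^{A}\xrightarrow{\ \mathrm{Nm}^{-1}\ }\SK[A]\longrightarrow\SK .
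\]
We call it \emph{rational} if it lies in the subring $\ZZ_p\subseteq\pi_0\SK$.
\end{defn}

\begin{example}\label{ex:E}
The image of $|A|$ in Lubin--Tate theory $E$ is known for every $A$, by work of Lurie, of Ben-Moshe, Carmeli, Schlank and Yanovski, and of Ben-Moshe \cite{CSY2,BMCSY,BM}. For a finite abelian $p$-group $M$, the image of $|BM|$ is the integer $|M|^{n-1}$.
\end{example}

Thus $|BC_p|$ is rational exactly when the element
\[
\xi_n:=|BC_p|-p^{n-1}\quad\in\quad\pi_0\SK
\]
vanishes. Barthel, Schlank, Stapleton and Weinstein \cite{BSSW} proved that $\pi_0\SK\otimes\QQ\cong\QQ_p$, so $\xi_n$ is always torsion.

\subsection{Motivation: the case of height one}

Carmeli and Yuan found that this torsion can be nonzero.

\begin{thm}[Carmeli--Yuan {\cite[Theorem A]{CY}}]\label{thm:CY}
In $\pi_0\Sph_{K(1)}$ one has $|BC_p|=1$ for $p$ odd, and $|BC_2|=1+\varepsilon$ for $p=2$, where $\varepsilon$ is the element of order two.
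\end{thm}

They deduce from this, by formal arguments, the $K(1)$-local cardinality of every $\pi$-finite $p$-space. Li \cite{Li} extended the computation to all $\pi$-finite spaces.

The odd primary half of Theorem \ref{thm:CY} holds because $\pi_0\SK\to\pi_0E$ is injective. Sparseness gives this injectivity whenever $n^2<2p-2$. The $2$-primary half uses a model for $\Sph_{K(1)}$ built from bilinear forms over a finite field. Neither argument applies at a general height, where the group $\pi_0\SK$ is not known.

\subsection{Outline of results}

\subsubsection{$K(n)$-local cardinalities}

Our main result extends the dichotomy of Theorem \ref{thm:CY} to higher heights.

\begin{thmx}\label{thm:main}
Let $n\geq 1$.
\begin{enumerate}
\item For $p$ odd, the cardinality $|BC_p|\in\pi_0\SK$ is rational if and only if $n<p$. In that case $|BM|=|M|^{n-1}$ for every finite abelian $p$-group $M$.
\item For $p=2$ and $n\neq 2$, the cardinality $|BC_2|\in\pi_0\SK$ is not rational.
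\end{enumerate}
\end{thmx}

\begin{rem}
We do not decide the one remaining case $p=n=2$. Also, the formal reduction from general $p$-spaces to $BC_p$ is special to height one, and we do not compute all cardinalities at higher heights.
\end{rem}

For $n<p$, we express $|BC_p|$ in terms of multiplication by $p$ on an exterior Hopf algebra with $n-1$ generators, which comes from the Cartier dual of the Lubin--Tate group. This shows that $|BC_p|$ is divisible by $p^{n-1}$. A bound on the torsion of $\pi_0\SK$ then gives equality.

\subsubsection{A character with values on Drinfeld's space}

For $n\geq p$ we need a ring in which $\xi_n$ survives. Put
\[
m=n-1,\qquad L=\ZZ_p^{m},\qquad V=L[1/p],\qquad G=\GL(L),\qquad P=V\rtimes G.
\]
Let $\Omega$ be Drinfeld's symmetric space, the complement of the $\QQ_p$-rational hyperplanes in $\PP^m_{\mathbb{C}_p}$. The group $P$ acts on it by affine transformations. We regard $[\Omega/P]$ as a stack on perfectoid spaces of characteristic $p$. For a spectrum $F$, let $F_\cO$ be obtained by tensoring $F$ with the spherical Witt vectors of the structure sheaf. Finally, let $[L/p]$ be the cohomotopy class of the finite $G$-set $L/p$.

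\begin{thmx}\label{thm:char}
For $n\geq2$ there is a map of commutative ring spectra
\[
\chi\colon\SK\longrightarrow\Gamma([\Omega/P],KU_\cO)
\]
such that $\chi(|BC_p|)$ divides $[L/p]$.
\end{thmx}

So $\xi_n\neq0$ as soon as $[L/p]$ is not divisible by $p^{m}$. The group $G$ contains elements of order $p$ exactly when $n\geq p$, and their fixed points on $L/p$ obstruct such divisibility over $BG$. It remains to see that the obstruction survives on $[\Omega/P]$. For $n\geq p$, set
\[
\nu=\min\{\,j(n+2-j)\ :\ 1\leq j\leq m,\ (p-1)\mid j\,\}.
\]
Call a spectrum $F$ \emph{$p$-finite} if $\bigoplus_i\pi_iF$ is a finite $p$-group.

\begin{thmx}\label{thm:detect}
Let $n\geq p$, and let $F$ be a $p$-finite spectrum with $\pi_iF=0$ for $i\geq\nu$. If a class $y\in F^0(B\GL(L/p))$ vanishes in $\pi_0\Gamma([\Omega/P],F_\cO)$, then it vanishes on every finite subgroup of $G$.
\end{thmx}

This range suffices for $n\geq 2p-1$. For $p\leq n\leq 2p-2$ we use a refinement, Proposition \ref{prop:refined}, which sums over several subgroups of order $p$ and holds in a larger range.

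\subsubsection{Consequences for $\pi_0\SK$}

The same method bounds the order of $\xi_n$ from below.

\begin{thm}\label{thm:order}
Let $p$ be odd. Then $p^a\xi_n\neq0$ whenever $0\leq a\leq \frac{n-1}{2p}-p$.
\end{thm}

\begin{rem}
Theorem \ref{thm:char} draws on several earlier constructions. The rings of \S\ref{sub:split} are Stapleton's splitting algebras \cite{Sta}. The divisibility is an equivariant version, for $BC_p$, of the compatibility of transchromatic characters with integration \cite{BM,Rag}. The perfectness of the splitting tower is the local form of a result of Caraiani and Scholze \cite{CS}, and the description of its completion follows Weinstein \cite{Wei}. Drinfeld's space was used to study $\SK$ in \cite{BSSW}. The map of \S\ref{sub:period} is a form of the characteristic $p$ two-tower isomorphism of Barthel, Mann, Ray, Schlank, Senger, Weinstein and Zhou \cite[Proposition 2.6.6]{BMR}. The resolution by flags in \S\ref{sec:coh} is Orlik's fundamental complex \cite{Orl}, which was used with mod $p$ coefficients in \cite{CDHN}.
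\end{rem}

\subsubsection*{Outline of paper}

Section \ref{sec:prelim} contains preliminaries on descent. Section \ref{sec:dual} proves the divisibility statement needed for $n<p$. Theorems \ref{thm:char} and \ref{thm:detect} are proved in \S\ref{sec:char} and \S\ref{sec:coh}; the two proofs are independent. In \S\ref{sec:comp} we deduce Theorems \ref{thm:main} and \ref{thm:order}.

\section{Cardinalities and descent}\label{sec:prelim}

\begin{notation}
Let $q=p^n$ and $k=\FF_q$. Let $H$ be the Honda formal group over $k$, with $[p](x)=x^q$. Put $D=\mathrm{End}(H)[1/p]$ and $\GG=\cO_D^\times\rtimes\mathrm{Gal}(k/\FF_p)$. Let $E$ be the Lubin--Tate spectrum of $H$. We write $\fm$ for the maximal ideal of $E_0=W(k)[[u_1,\dots,u_m]]$ and $\bG$ for the universal $p$-divisible group over $E_0$. We write $\mu\subseteq\ZZ_p^\times$ for the $(p-1)$-st roots of unity, and $C(-,-)$ for continuous functions.
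\end{notation}

Let $R^\bullet$ be the $K(n)$-local Amitsur complex of $E$. By \cite{DH}, its totalization is $\SK$, and $\pi_*R^\bullet=C(\GG^\bullet,E_*)$ is the complex of continuous cochains.

\subsection{Cardinalities as integrals}

Let $I$ be a small category, and let $S$ be a commutative $R^\bullet$-algebra in $\mathrm{Fun}(\Delta\times I,\Sp)$. We write $\Mod(S)$ for its $\infty$-category of modules, with the objectwise, uncompleted, tensor product. The endomorphism ring of the unit $\one$ is $\lim S$. A module which is objectwise perfect and compatible with base change along $\Delta\times I$ is dualizable, and its dual is computed objectwise.

For a finite abelian $p$-group $M$, put
\[
A_M=S\otimes_{R^\bullet}L_{K(n)}(R^\bullet[BM]).
\]
This is a commutative algebra in $\Mod(S)$ with an augmentation $\epsilon\colon A_M\to\one$. We need its Frobenius structure, which goes back to Strickland \cite{Str}.

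\begin{lem}\label{lem:integral}
For $Y\in\Mod(S)$ there is an equivalence $Y\simeq\hom_{A_M}(\one,A_M\otimes Y)$ under which the composite
\[
\hom_{A_M}(\one,A_M\otimes Y)\longrightarrow A_M\otimes Y\xrightarrow{\ \epsilon\ }Y
\]
is multiplication by $|BM|$.
\end{lem}

\begin{proof}
The assignment $X\mapsto\SK[X]$ is a symmetric monoidal functor on spans of $\pi$-finite spaces \cite{Har}. It remains symmetric monoidal after base change to $S$, because dualizable $K(n)$-local spectra give perfect $E$-modules \cite[Theorem 8.6]{HS}.

Let $t\colon A_M\to\one$ be given by the span $BM\leftarrow\mathrm{pt}\to\mathrm{pt}$. Its composite with the multiplication is the span $BM\times BM\leftarrow BM\to\mathrm{pt}$ whose left leg is the antidiagonal. This is a perfect pairing, so $A_M\simeq A_M^\vee$ as $A_M$-modules. Hence
\[
\hom_{A_M}(\one,A_M\otimes Y)\simeq\hom_{A_M}(\one,\hom(A_M,Y))\simeq Y.
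\]
The resulting map $Y\to A_M\otimes Y$ comes from the element of $A_M$ that corresponds to $\epsilon\in A_M^\vee$. That element is the span $\mathrm{pt}\leftarrow BM=BM$, whose composite with $\epsilon$ is $|BM|$.
\end{proof}

\subsection{A bound on torsion}

\begin{lem}\label{lem:exponent}
If $2\leq n\leq p-1$, then $p^{n-1}$ annihilates the kernel of $\pi_0\SK\to E_0$.
\end{lem}

\begin{proof}
Let $\mathrm{Fil}^s$ be the descent filtration on $\pi_0\SK$. The kernel is $\mathrm{Fil}^1$, and $\mathrm{Fil}^s/\mathrm{Fil}^{s+1}$ is a subquotient of $H^s(\GG,E_s)$. The center $\ZZ_p^\times$ acts trivially on this group. So the group vanishes unless $s=2i(p-1)$, and it is killed by $p$ when $0<i<p$. Therefore
\[
p^e\,\mathrm{Fil}^1\subseteq\mathrm{Fil}^{n^2+1},\qquad e=\lfloor n^2/(2p-2)\rfloor\leq n/2.
\]
If $n<p-1$, then $\GG$ has cohomological dimension $n^2$ and we are done.

Let $n=p-1$. Above degree $n^2$, the cohomology of $\cO_D^\times$ is its Farrell cohomology. This agrees with the Farrell cohomology of the normalizer of a subgroup $C_p$ \cite[Theorem 1.3]{Sym}. The normalizer contains $C_p\times\ZZ_p^n$ with index prime to $p$; see \cite[\S2.1]{BLL}. Hence a finite $\FF_p[\GG]$-module that is free over $\FF_p[C_p]$ has no cohomology above degree $n^2$.

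Let $X$ be the $p$-adic stable summand of $\mathbb{CP}^{p(p-1)}$ on which $\mu$ acts trivially. Then $E^0(X)/\fm$ has basis $x^{j(p-1)}$ for $1\leq j\leq p$. If $g\in\cO_D^\times$ has order $p$, then $g-1$ is a uniformizer, so $g(x)=x+cx^p+\cdots$ with $c\neq0$. Thus
\[
(g-1)x^{j(p-1)}=-jc\,x^{(j+1)(p-1)}+\cdots,
\]
and $E^0(X)/\fm$ is free over $k[C_p]$. So is every $\fm$-adic graded piece of $E_t(X\otimes X^\vee)$. It follows that $H^s(\GG,E_*(X\otimes X^\vee))=0$ for $s>n^2$, and that coevaluation $\SK\to L_{K(n)}(X\otimes X^\vee)$ kills $\mathrm{Fil}^{n^2+1}$. Its composite with evaluation is the Euler characteristic of $X$, which is $p$. Hence $p^{n/2+1}\mathrm{Fil}^1=0$. This proves the lemma for $p\geq5$.

For $p=3$ and $n=2$ we show that $\mathrm{Fil}^5=0$. By \cite[Theorem 1.1]{Sym} (see also \cite{BLL}), for $s>4$ the $E_2$-page agrees with
\[
\FF_3[\beta^{\pm1},\Delta^{\pm1}]\otimes\Lambda(\alpha,a_0,a_1),
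\]
where the generators have bidegrees $(s,t)=(2,12)$, $(0,24)$, $(1,4)$, $(1,0)$, $(1,36)$. No monomial has bidegree $(8,8)$ or $(12,12)$. The $E_\infty$-page vanishes for $s>13$ by \cite[Theorem 4.2]{GHMR}.
\end{proof}

\section{The dual formal group}\label{sec:dual}

In this section $2\leq n\leq p-1$, so that $1\leq m\leq p-2$. We work in $\Mod(R^\bullet)$. Our goal is the following statement.

\begin{prop}\label{prop:divisible}
For $r\geq1$, the element $|BC_{p^r}|$ is divisible by $p^{rm}$ in $\pi_0\SK$.
\end{prop}

\subsection{An exterior Hopf algebra}

\begin{constr}
For a finitely generated $\ZZ_p$-module $\Lambda$, define augmented commutative algebras
\[
\cA(\Lambda)=\lim_r A_{\Lambda/p^r},\qquad \cH(\Lambda)=\one\otimes_{\cA(\Lambda)}\one .
\]
Put $\cA=\cA(\ZZ_p)$ and $\cH=\cH(\ZZ_p)$. For $a\in\ZZ_p$, write $[a]$ for the maps induced by multiplication by $a$.
\end{constr}

In cosimplicial degree $0$, the ring $\pi_0A_{\ZZ/p^r}$ is the ring of functions on $\bG^\vee[p^r]$, where $\bG^\vee$ is the Cartier dual of $\bG$. Since $n\geq2$, the group $\bG^\vee$ is connected of dimension $m$. It is therefore a formal Lie group on which $[p^r]$ is finite free \cite[\S2]{Tate}. As $\pi_0R^i$ is $\fm$-adically complete, we obtain
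\[
\pi_*\cA^i=\pi_*R^i[[x_1,\dots,x_m]],
\]
where the coordinates may be pulled back along any structure map $R^0\to R^i$. This has three consequences.
\begin{enumerate}
\item The base change of $[p^r]\colon\cA\to\cA$ along the augmentation of its source is $A_{\ZZ/p^r}$.
\item The $\cA$-module $\one$ is objectwise a Koszul complex, compatibly with base change. So it is dualizable. Its dual $\ell=\hom_\cA(\one,\cA)$ is an invertible object of $\Mod(R^\bullet)$.
\item The ring $\pi_*\cH^i$ is an exterior algebra over $\pi_*R^i$ on the cotangent space of $\bG^\vee$, placed in degree one.
\end{enumerate}
The same computation for $\ZZ_p^a$ shows that $\cH(-)$ takes sums of free modules to tensor products. So the diagonal of $\ZZ_p$ induces a counital comultiplication on $\cH$, and $[a+b]$ is the convolution of $[a]$ and $[b]$.

The idempotents of $\ZZ_p[\mu]$ split $\cH$. Since $m\leq p-2$, the characters $z\mapsto z^j$ of $\mu$ are distinct for $0\leq j\leq m$. We get
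\[
\cH\simeq\cH_0\oplus\dots\oplus\cH_m,\qquad\cH_0\simeq\one,
\]
where the homotopy groups of $\cH_j$ form the $j$-th exterior power. The next lemma is modeled on the decomposition of the motive of an abelian scheme \cite{Kun}.

\begin{lem}\label{lem:weights}
For every positive integer $a$, the map $[a]$ acts on $\cH_j$ as multiplication by $a^j$.
\end{lem}

\begin{proof}
For $j<p$, the object $\Sym^j\cH_1$ is a retract of $\cH_1^{\otimes j}$. On homotopy groups we see that multiplication $\Sym^j\cH_1\to\cH_j$ is an equivalence for $j\leq m$. Since $m+1<p$, we also see that $\Sym^{m+1}\cH_1=0$. So multiplication $\cH_1^{\otimes(m+1)}\to\cH$ is null. It follows that multiplication $\cH_i\otimes\cH_j\to\cH$ is null whenever $i+j>m$.

The comultiplication is $\mu$-equivariant, so it maps $\cH_1$ to the sum of the $\cH_i\otimes\cH_j$ with $i+j\equiv1 \pmod{p-1}$. The two components with $i+j=1$ are identities, by counitality. The others have $i+j\geq p$ and are killed by multiplication. Hence $[a+b]=[a]+[b]$ on $\cH_1$, which proves the case $j=1$. The general case follows because $[a]$ is multiplicative and $\cH_1^{\otimes j}\to\cH_j$ has a section.
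\end{proof}

\subsection{Relating $|BC_{p^r}|$ to the top exterior power}

\begin{proof}[Proof of Proposition \ref{prop:divisible}]
Write $[p^r]$ as $\cA'\to\cA$, with primes on all objects attached to the source. Put $A=A_{\ZZ/p^r}\simeq\one\otimes_{\cA'}\cA$. For every $\cA'$-module $N$, dualizability gives
\[
\hom_{\cA'}(\one,N)\simeq(\one\otimes_{\cA'}N)\otimes\ell' .
\]
Restriction of scalars and the augmentation of $\cA$ therefore give a commutative diagram
\[
\begin{tikzcd}
\ell=\hom_\cA(\one,\cA)\arrow[r]\arrow[d,"c"'] & \hom_{\cA'}(\one,\cA)\simeq A\otimes\ell'\arrow[r,"\epsilon"]\arrow[d] & \ell'\arrow[d,equal]\\
\cH^\vee=\hom_\cA(\one,\one)\arrow[r,"{[p^r]^\vee}"] & \hom_{\cA'}(\one,\one)\simeq\cH'\otimes\ell'\arrow[r,"\epsilon"] & \ell' .
\end{tikzcd}
\]
The upper middle term is the $A$-module $\hom_\cA(A,\cA)$. By adjunction, the upper left arrow identifies $\ell$ with $\hom_A(\one,A\otimes\ell')$. By Lemma \ref{lem:integral}, the top row is $|BC_{p^r}|$ times an equivalence $\ell\simeq\ell'$.

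The map $c$ is equivariant for the actions of $\mu$ by transport of structure. The homotopy groups of $\ell$ are given by the determinant of the tangent space of $\bG^\vee$. So $\ell$ is isotypic for $\mu$, with the same character as $\cH_m^\vee$. Therefore $c$ factors through $\cH_m^\vee$. By Lemma \ref{lem:weights}, the composite $[p^r]^\vee c$ is divisible by $p^{rm}$, and hence so is the top row. Since $\ell$ is invertible, its endomorphism ring is $\Tot R^\bullet=\SK$, and the claim follows.
\end{proof}

\section{Relating $\SK$ to Drinfeld's space}\label{sec:char}

In this section $p$ is arbitrary and $n\geq2$. We prove Theorem \ref{thm:char} in three steps. We describe the tower that splits $\bG$ over the ordinary locus, we prove the divisibility over this tower, and we map $[\Omega/P]$ to its quotient.

\begin{notation}
Let $G_r=\GL(L/p^r)$. The class $[L/p]\in\pi_0\Sph^{BG_1}$ is the composite of the transfer $\Sph\to\Sph[L/p]$ with the fold map. Let $\KK=\mathbb{C}_p^\flat$, and fix an embedding $k\subseteq\KK$.

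For a perfect $\FF_p$-algebra $T$ and a spectrum $F$, put $F(T)=(F\otimes\Sph_{W(T)})^\wedge_p$. For a small v-stack $X$ over $\KK$, let $\Gamma(X,F_\cO)$ be the limit of the $F(T)$ over affinoid perfectoids $\Spa(T,T^+)\to X$. The structure sheaf is v-acyclic on affinoid perfectoids \cite[\S8]{Sch2}. So $F_\cO$ is a v-sheaf when $F$ is $KU$ or is $p$-finite.
\end{notation}

\subsection{The splitting tower}

Let $Y=\Spec(E_0/p)[u_1^{-1}]$. Over $Y$, the group $\bG$ is an extension of an \'etale group $\bG^\et$ of height $m$ by a connected group $\bG^0$ of height one. Let
\[
Z_r\subseteq\Hom(p^{-r}L/L,\bG_Y)
\]
be the open and closed subscheme of maps that induce an isomorphism onto $\bG^\et[p^r]$.

Drinfeld level $p^r$ structures on $\bG$ are classified by a regular local ring, finite over $E_0$. The coordinates $x_{1,r},\dots,x_{n,r}$ of the universal basis are a regular system of parameters \cite[Proposition 4.3]{Dri}. Let $B_r$ be the quotient by $x_{n,r}$. Since $x_{n,r}$ divides $p$, we have
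\[
B_r=k[[x_{1,r},\dots,x_{m,r}]].
\]
Put $B=\colim_rB_r$. Let $\widehat B$ be its completion at the maximal ideal $J$ of $B_1$.

Over $B$ we have a map $x\colon L\to T_p\bG$, and an identification $\iota$ of $\bG$ modulo $\fm$ with $H$. An element $(d,g)\in\cO_D^\times\times G$ acts by replacing $(\iota,x)$ with $(d\iota,xg^{-1})$. Let $\widetilde H=\lim_pH$ be the universal cover of $H$.

\begin{lem}\label{lem:tower}
\hfill
\begin{enumerate}
\item We have $Z_r=\Spec B_r[u_1^{-1}]$.
\item Every element of $B_r$ has a $p$-th root in $B_{r+1}$. In particular $B$ is perfect.
\item The composite $\iota x$ gives an equivariant isomorphism $\Spf\widehat B\cong\Hom(L,\widetilde H)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $x_1,\dots,x_m$ be points of $\bG[p^r]$ over a $Y$-scheme. For $a\in\FF_p^m$ put $y_a=p^{r-1}\sum a_ix_i$. Then $(x_1,\dots,x_m,0)$ is a Drinfeld basis exactly when $\bG[p]$ is the divisor $\sum_ap[y_a]$. The group $\bG^0[p]$ is the kernel of Frobenius, so $p[y_a]$ is the coset $y_a+\bG^0[p]$. The condition therefore says that the $y_a$ exhaust $\bG^\et[p]$.

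(2) Let $I_r\to Y$ be the finite \'etale scheme of bases of $\bG^\et[p^r]$. The map $Z_r\to I_r$ is a torsor under $\bG^0[p^r]^m$. This group has order $p^{rm}$ and is killed by the $r$-th power of Frobenius. By (1), $\cO(Z_r)$ is a regular domain. Thus
\[
\cO(I_r)\subseteq\cO(Z_r)\subseteq\cO(I_r)^{1/p^r}.
\]
The last ring also has degree $p^{rm}$ over the first, since $u_1,\dots,u_m$ is a $p$-basis. By normality, the second inclusion is an equality. Hence $\cO(Z_r)^{1/p}\subseteq\cO(Z_{r+1})$. The claim follows because $B_{r+1}$ is normal.

(3) We have $[p^{r-1}](x)\equiv x^{q^{r-1}}$ modulo $\fm x$. So $x_{i,1}\equiv x_{i,r}^{q^{r-1}}$ modulo $J\fm_{B_r}$. By Nakayama's lemma, the elements $x_{i,r}^{q^{r-1}}$ generate $JB_r$. Moreover $x_{i,r}\equiv x_{i,r+1}^q$ modulo $J$. Hence
\[
B/J\cong k[X_1^{1/p^\infty},\dots,X_m^{1/p^\infty}]/(X_1,\dots,X_m),\qquad x_{i,r}\mapsto X_i^{1/q^{r-1}}.
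\]
Since $B$ is perfect, $\widehat B$ is the limit of $B/J$ along Frobenius. This limit is $k[[X_1^{1/p^\infty},\dots,X_m^{1/p^\infty}]]$, which represents $\widetilde H^m$. Its tautological point is $\iota x\in\widetilde H(B/J)^m=\widetilde H(\widehat B)^m$.
\end{proof}

Put $\Pi=\{(d,g)\in\cO_D^\times\times G:\Nrd d=\det g\}$.

\begin{lem}\label{lem:det}
Over $B[u_1^{-1}]$, the group $\bG^0$ is $\Pi$-equivariantly isomorphic to the pullback of a height one formal group over $k$ with trivial action.
\end{lem}

\begin{proof}
Over a perfect ring, $p$-divisible groups are equivalent to Dieudonn\'e modules \cite[Theorem 6.4]{Lau}. Take the $n$-th exterior power of the covariant Dieudonn\'e module of $\bG_B$ and of its Verschiebung. Since $\bG$ has dimension one, this defines a multiplicative group $\bigwedge^n\bG$ of height one.

The ring $B$ is henselian local with residue field $k$. So $\bigwedge^n\iota$ lifts uniquely to an isomorphism $\bigwedge^n\bG\cong(\bigwedge^nH)_B$. After inverting $u_1$, the splitting $x$ identifies $\bG^0\otimes\det L$ with $\bigwedge^n\bG$. The element $(d,g)$ multiplies the composite of these two isomorphisms by $\Nrd(d)\det(g)^{-1}$.
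\end{proof}

\subsection{Splitting algebras}\label{sub:split}

Let $\Lambda_r$ be the Pontryagin dual of $p^{-r}L/L$. Then $E^0(B\Lambda_r)$ represents $\Hom(p^{-r}L/L,\bG)$. The homotopy groups of $L_{K(1)}\big((R^i)^{B\Lambda_r}\big)$ are obtained from those of $(R^i)^{B\Lambda_r}$ by inverting $u_1$ and completing at $p$. The subscheme $Z_r$ is invariant under $\GG\times G_r$, so it determines a direct factor $S_r^i$ of this ring.

The $S_r^i$ form a commutative $R^\bullet$-algebra $S_r$ on $\Delta\times BG_r$, naturally in $r$. Each $S_r^i$ is even and has torsion-free homotopy groups, with
\[
\pi_0(S_r^i)/p=C(\GG^i,B_r)[u_1^{-1}].
\]

\begin{prop}\label{prop:divides}
In $\pi_0\lim_{\Delta\times BG_1}S_1$, the element $|BC_p|$ divides $[L/p]$.
\end{prop}

\begin{proof}
Identify $L/p$ with $\Hom(\Lambda_1,C_p)$. Evaluation $L/p\times B\Lambda_1\to BC_p$ is a $G_1$-equivariant family of homomorphisms $L/p\to BC_p$, parametrized by $B\Lambda_1$. It induces a map of augmented commutative algebras
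\[
f\colon\one[L/p]\longrightarrow A:=A_{C_p}
\]
in $\Mod(S_1)$. On $\pi_0$ modulo $p$, this is the Cartier dual of the tautological map $L/p\to\bG[p]$.

The group $\bG^0[p]^\vee$ is \'etale. So the kernel of $\bG[p]^\vee\to\bG^0[p]^\vee$ is open and closed. It determines a decomposition $A\simeq A'\times A''$, and $\epsilon$ factors through $A'$. Since $L/p\to\bG^\et[p]$ is an isomorphism over $Z_1$, the composite $\one[L/p]\to A\to A'$ is an equivalence modulo $p$. Both sides are $p$-complete, so it is an equivalence.

The transfer $\one\to\one[L/p]$ is equivariant for the affine group $L/p\rtimes G_1$. It therefore gives an $A$-linear map $\one\to A'\to A$, whose composite with $\epsilon$ is $[L/p]$. Now apply Lemma \ref{lem:integral}.
\end{proof}

\subsection{The period map}\label{sub:period}

Let $\PP$ be the projective space of lines in $(V\oplus\QQ_p)\otimes\mathbb{C}_p$, and let $\partial\PP$ be the hyperplane defined by $V$. Then $\Omega\subseteq\mathbb{A}:=\PP\smallsetminus\partial\PP$.

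We use three facts about the Fargues--Fontaine curve $X_S$ of an affinoid perfectoid $S=\Spa(T,T^+)$ over $\KK$ \cite[\S II.2 and Theorem III.4.5]{FS}.
\begin{itemize}
\item At a geometric point, every vector bundle is a sum of bundles $\cO(\lambda)$.
\item If $\cE$ is isomorphic to $\cO(1/n)$ at all geometric points, then the isomorphisms $\cE\cong\cO(1/n)$ form a pro-\'etale $D^\times$-torsor over $S$.
\item There is a $D$-linear isomorphism $H^0(X_S,\cO(1/n))\cong\widetilde H(T^+)$.
\end{itemize}

\begin{lem}\label{lem:period}
There are a $\Pi$-torsor $\mathcal T\to[\Omega/P]$, lifting the tautological $G$-torsor, and a $\Pi$-equivariant map $\mathcal T\to\Spf\widehat B$ along which $u_1$ becomes invertible in $\cO_{\mathcal T}$.
\end{lem}

\begin{proof}
The untilt over $\mathbb{C}_p$ defines a divisor $\infty$ on $X_S$. Fix an isomorphism $\det\cO(1/n)\cong\det L\otimes\cO(\infty)$ over $\KK$. For $z\in\Omega(S)$, let
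\[
(V\oplus\QQ_p)\otimes\cO\ \subseteq\ \cE_z\ \subseteq\ (V\oplus\QQ_p)\otimes\cO(\infty)
\]
be the modification which allows a pole in the direction of the line $z$. Projection to the last coordinate gives an extension
\[
0\to V\otimes\cO\to\cE_z\to\cO(\infty)\to0 .
\]
It is $P$-equivariant, and $V\subseteq P$ acts trivially on the outer terms.

At a geometric point, $\cE_z$ has degree one and is generically generated by sections. So it is $\cO(1/t)\oplus\cO^{n-t}$ for some $t$. A nonzero map $\cE_z\to\cO$ would restrict to a nonzero rational linear form vanishing on $z$. Since $z\in\Omega$, we get $t=n$.

Let $\mathcal T\to[\Omega/V]$ classify the isomorphisms $\cE_z\cong\cO(1/n)$ which respect the given identifications of the determinants. The reduced norm $D^\times\to\QQ_p^\times$ is open and surjective, so $\mathcal T$ is a $\Pi$-torsor over $[\Omega/P]$. The map $L\to H^0(\cE_z)\cong\widetilde H(T^+)$ defines an equivariant map $\mathcal T\to\Spf\widehat B$, by Lemma \ref{lem:tower}(3).

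At each geometric point, the map $L\to\widetilde H(T^+)$ is injective, and it factors through $x\colon L\to T_p\bG$. So $\bG$ has \'etale height $m$ there, which means that $u_1\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char}]
Take the cosimplicial cobar construction for the action of $G_r$ on $S_r^\bullet$, pass to the diagonal, and put
\[
S^i=\Big(\colim_r\prod\nolimits_{G_r^i}S_r^i\Big)^\wedge_p .
\]
We have maps $\SK\to\lim_{\Delta\times BG_1}S_1\to\Tot S^\bullet$. Each $S^i$ is $K(1)$-local and even periodic, with torsion-free homotopy groups. Its Quillen formal group reduces to $\bG^0$ over
\[
\kappa^i:=\pi_0(S^i)/p=\colim_r\,C(\GG^i\times G_r^i,B_r)[u_1^{-1}].
\]
The $p$-th root map $B_r\to B_{r+1}$ of Lemma \ref{lem:tower}(2) is a local homomorphism, hence continuous. So $\kappa^i$ is perfect.

It follows that $S^i$ is the Lubin--Tate spectrum of the pair $(\kappa^i,\bG^0)$. Likewise $KU(T)$ is the Lubin--Tate spectrum of $(T,\widehat\GG_m)$. Lubin--Tate spectra form a fully faithful functor on such pairs \cite[Theorems 5.0.2 and 5.4.1]{Lur}.

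Now let $\Spa(T,T^+)\to[\Omega/P]$ be given. Since $\Pi$ is profinite, the pullback of $\mathcal T$ is affinoid perfectoid, with ring of functions $T^0$, say. The rings of its \v{C}ech nerve are $T^i=C(\Pi^i,T^0)$. Lemma \ref{lem:period} gives a cosimplicial map $\kappa^\bullet\to T^\bullet$. Fix an isomorphism over $\KK$ between $\widehat\GG_m$ and the constant group of Lemma \ref{lem:det}. We obtain a cosimplicial map of pairs
\[
(\kappa^\bullet,\bG^0)\longrightarrow(T^\bullet,\widehat\GG_m).
\]
By full faithfulness, it induces
\[
\Tot S^\bullet\longrightarrow\Tot KU(T^\bullet)\simeq KU(T),
\]
naturally in $\Spa(T,T^+)\to[\Omega/P]$. Passing to the limit defines $\chi$.

The composite $\Sph^{G_1^\bullet}\to S^\bullet\to KU(T^\bullet)$ is determined by its effect on idempotents. So the induced map out of $\Sph^{BG_1}$ is pullback along the tautological $G_1$-torsor. The divisibility now follows from Proposition \ref{prop:divides}.
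\end{proof}

\section{The cohomology of $[\Omega/P]$}\label{sec:coh}

In this section $n\geq p$, and $F$ denotes a $p$-finite spectrum. To prove Theorem \ref{thm:detect}, we pair sections of $F_\cO$ with compactly supported classes. This maps $\Gamma([\Omega/P],F_\cO)$ to a theory that can be computed from flags of rational subspaces. All functors of $F$ below are exact, so connectivity statements reduce to the case $F=\FF_p$.

\subsection{The resolution by flags}

Let $\widetilde P=V\rtimes\GL(V)$ act on a diamond $X$, and let $\mathcal F$ be a truncated sheaf of spectra on $[X/\widetilde P]$. We write $R\Gamma(X,\mathcal F)$ for the sheaf on discrete $\widetilde P$-sets given by $\widetilde P/K\mapsto\Gamma([X/K],\mathcal F)$. Its homotopy sheaves are smooth representations of $\widetilde P$. For $X$ spatial and $\mathcal F$ \'etale, they are the \'etale cohomology groups of $X$, by the comparison and continuity results of \cite[\S14]{Sch2}.

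Let $\tau\subseteq\{1,\dots,m\}$. We always write $j=\max\tau$, with $j=0$ if $\tau=\emptyset$. Consider the following spaces of flags whose set of codimensions is $\tau$:
\begin{itemize}
\item $\overline\Fl_\tau$, the compact space of flags of rational linear subspaces of $\PP$;
\item $\Fl^\aff_\tau\subseteq\overline\Fl_\tau$, the open subset of flags of affine subspaces of $V$;
\item $\Fl_\tau=\Fl_\tau^\aff/V$, the compact space of flags of linear subspaces of $V$.
\end{itemize}
Let $X_\tau\subseteq\overline\Fl_\tau\times\PP$ be the locus where the point lies on every member of the flag. Let $\partial X_\tau$ be the preimage of $\partial\PP$. Define
\begin{align*}
Q_\tau(F)&=\fib\big(R\Gamma(X_\tau,F)\to R\Gamma(\partial X_\tau,F)\big),\\
N(F)&=\fib\big(R\Gamma(\PP,F_\cO)\to R\Gamma(\partial\PP,F_\cO)\big).
\end{align*}
Let $Q_\Omega(F)$ be $R\Gamma(\PP,-)$ of the extension by zero of the constant sheaf $F$ on $\Omega$. Note that $Q_\emptyset(F)$ is the analogous object for $\mathbb{A}$.

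\begin{lem}\label{lem:flags}
\hfill
\begin{enumerate}
\item The total fiber of the cube $\tau\mapsto Q_\tau(F)$ is $Q_\Omega(F)$.
\item We have $Q_\tau(\FF_p)\simeq C_c(\Fl_\tau^\aff,\FF_p)[-2(m-j)]$.
\item The natural map $Q_\emptyset(\FF_p)\otimes_{\FF_p}\KK\to N(\FF_p)$ is an equivalence, where $\KK$ is taken to be discrete.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Consider the cube of direct images of $F$ along the maps $X_\tau\to\PP$. Its stalk at a geometric point $z$ is the cube of cochains on the profinite sets of flags through $z$. If $z\in\Omega$, these sets are empty for $\tau\neq\emptyset$. Otherwise there is a smallest rational subspace through $z$, of codimension $c\geq1$. For $c\notin\tau$, adjoining this subspace identifies the sets for $\tau$ and $\tau\cup\{c\}$, so the total fiber vanishes at $z$. The total fiber is therefore the extension by zero from $\Omega$. The same computation shows that the $\partial X_\tau$ contribute nothing.

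(2) Push forward to $\overline\Fl_\tau$. The stalk at a flag is the cohomology of its smallest member relative to the part at infinity. This vanishes off $\Fl^\aff_\tau$. On $\Fl_\tau^\aff$ it is the top cohomology of a projective space of dimension $m-j$, which is canonically $\FF_p(j-m)$.

(3) Let $X$ be $\PP$ or $\partial\PP$, and let $\varpi\in\KK$ be a pseudo-uniformizer. The primitive comparison theorem \cite[Theorem 5.1]{Sch1} shows that
\[
H^*(X,\FF_p)\otimes\cO_\KK/\varpi^a\longrightarrow H^*(X,\cO^+/\varpi^a)
\]
is an almost isomorphism for every $a$. By the Hochschild--Serre spectral sequence, the same holds for $[X/K]$ with $K\subseteq\widetilde P$ compact open. The groups $H^i([X/K],\FF_p)$ are finite. Taking the limit over $a$ and inverting $\varpi$ gives $H^*([X/K],\FF_p)\otimes\KK\cong H^*([X/K],\cO)$. Now let $K$ shrink.
\end{proof}

\subsection{The dual theories}

Let $\Sph_a=\tau_{\leq a}(\Sph/p^a)$; these form a tower of $p$-finite spectra. If a spectrum $Y$ is bounded above and killed by a power of $p$, then $\colim_a\map(\Sph_a,Y)\simeq Y$.

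\begin{constr}\label{constr:Phi}
For a compact open subgroup $K\subseteq\GL(V)$, put
\[
\Phi_\tau(K;F)=\colim_a\ \map_{V\rtimes K}\big(Q_\tau(\Sph_a),N(F)\big).
\]
Define $\Phi_\Omega$ in the same way from $Q_\Omega$, and put $\Phi_+=\colim_{\tau\neq\emptyset}\Phi_\tau$. Lemma \ref{lem:flags}(1) gives a cofiber sequence
\begin{equation}\label{eq:cofiber}
\Phi_+\longrightarrow\Phi_\emptyset\longrightarrow\Phi_\Omega .
\end{equation}
The functor $\Phi_+$ has a finite filtration with graded pieces $\Sigma^{|\tau|-1}\Phi_\tau$, for $\tau\neq\emptyset$.

A map $\Sph_a\to F_\cO$ over $\Omega$ is the same as a map over $\PP$ out of the extension by zero. Taking cohomology of $\PP$ relative to $\partial\PP$, and doing the same for $\mathbb{A}$, we obtain a commutative diagram
\begin{equation}\label{eq:square}
\begin{tikzcd}
\Gamma(BK,F(\KK))\arrow[r] & \Gamma([\mathbb{A}/V\rtimes K],F_\cO)\arrow[r]\arrow[d] & \Phi_\emptyset(K;F)\arrow[d]\\
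 & \Gamma([\Omega/V\rtimes K],F_\cO)\arrow[r] & \Phi_\Omega(K;F).
\end{tikzcd}
\end{equation}
The first term is continuous cohomology with discrete constant coefficients.
\end{constr}

\begin{lem}\label{lem:ext}
In the derived category of smooth representations, we have
\[
\Phi_\tau(K;\FF_p)\simeq R\Hom_{V\rtimes K}\big(C_c(\Fl^\aff_\tau,\FF_p),\KK\big)[-2j].
\]
Moreover, the composite of the top row of \eqref{eq:square} is an equivalence for every $F$.
\end{lem}

\begin{proof}
We claim that $\FF_p\otimes Q_\tau(\Sph_a)\to Q_\tau(\FF_p)$ is a pro-isomorphism on each homotopy sheaf. By Lemma \ref{lem:flags}(2), the exact functor $Q_\tau$ lowers connectivity by at most $2m$. So in a given range of degrees we may replace the tensor factor $\FF_p$ by a finite skeleton $Y$. Then $Y\otimes Q_\tau(\Sph_a)\simeq Q_\tau(Y\otimes\Sph_a)$. The map $Y\otimes\Sph_a\to\FF_p$ is a pro-isomorphism on homotopy groups in a range that grows with $Y$. This proves the claim.

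Since $N(\FF_p)\simeq\KK[-2m]$ is a truncated $\FF_p$-module, the formula now follows from Lemma \ref{lem:flags}. For $F=\FF_p$, it identifies the top row of \eqref{eq:square} with inflation from $K$ to $V\rtimes K$. This is an equivalence, because the restriction maps $H^i(p^{-r-1}L,\KK)\to H^i(p^{-r}L,\KK)$ vanish for $i>0$. The general case follows by exactness.
\end{proof}

Consequently, a class $y$ as in Theorem \ref{thm:detect} lifts to $\pi_0\Phi_+(G;F)$. Our remaining task is to control $\Phi_+$.

\subsection{A vanishing range}

We regard $\mu$ as a group of scalars in $G$. Put
\[
d_\tau=3j+\dim\Fl_\tau,\qquad \Psi_\tau(F)=\colim_{K\supseteq\mu}\Phi_\tau(K;F).
\]

\begin{lem}\label{lem:range}
Let $K\subseteq G$ be an open subgroup containing $\mu$.
\begin{enumerate}
\item If $p-1$ does not divide $j$, then $\Phi_\tau(K;\FF_p)=0$.
\item We have $\pi_{-i}\Phi_\tau(K;\FF_p)=0$ for $i<d_\tau$.
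\item If $p-1$ divides $j$, then $\Psi_\tau(\FF_p)$ is concentrated in degree $-d_\tau$. There it is the space of sections of an equivariant sheaf on $\Fl_\tau$ whose stalks are one-dimensional over $\KK$.
\end{enumerate}
\end{lem}

\begin{proof}
Homotopy fixed points for a finite group preserve (1) and (2). So we may assume that $K=\mu\times K'$, with $K'$ a torsion-free pro-$p$ group.

Put $P_r=p^{-r}L\rtimes K$. By the theorems of Lazard and Serre \cite[I.4.5]{Ser}, this is a Poincar\'e duality group at $p$ of dimension $e=m+m^2$. Its mod $p$ orientation module is $\delta=\det(L/p)$. For a smooth representation $Y$ over $\FF_p$, we thus have
\[
\Ext^i_{P_r}(Y,\KK)=\Hom\big(H^{e-i}(P_r,Y\otimes\delta),\KK\big),
\]
and restriction is dual to corestriction. The group $V\rtimes K$ is the increasing union of the open subgroups $P_r$. Hence $\Ext^i_{V\rtimes K}(Y,\KK)$ is the $\KK$-valued dual of $\colim_rH^{e-i}(P_r,Y\otimes\delta)$, where the colimit is along corestrictions.

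Take $Y=C_c(\Fl_\tau^\aff,\FF_p)$. The orbits of $V\rtimes K$ on $\Fl^\aff_\tau$ are open, and they correspond to the finitely many orbits of $K$ on $\Fl_\tau$. Let $x\in\Fl_\tau$ have smallest member $W$ and stabilizer $K_x$. Put $W_r=W\cap p^{-r}L$. The orbit of $x$ in $\Fl_\tau^\aff$ is the increasing union of the compact open sets $P_r/(W_r\rtimes K_x)$. By Shapiro's lemma, it contributes
\[
\colim_r H^{e-i}(W_r\rtimes K_x,\delta),
\]
again along corestrictions.

Corestriction $H^a(W_r,\FF_p)\to H^a(W_{r+1},\FF_p)$ is dual to restriction in degree $m-j-a$. So it is an isomorphism for $a=m-j$ and zero otherwise. We now apply the Hochschild--Serre spectral sequence and Lemma \ref{lem:ext}, and use $\dim K_x=m^2-\dim\Fl_\tau$. This gives
\begin{equation}\label{eq:formula}
\pi_{-i}\Phi_\tau(K;\FF_p)\cong\bigoplus_{x\in K\backslash\Fl_\tau}\Hom\big(H^{\dim K_x+d_\tau-i}(K_x,\delta_x),\KK\big),
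\end{equation}
where $\delta_x=\det(L/W_0)\otimes\FF_p$.

The central subgroup $\mu\subseteq K_x$ acts on $\delta_x$ by $z\mapsto z^j$, which gives (1). The group $K_x$ has cohomological dimension $\dim K_x$, which gives (2).

For (3), shrinking $K$ acts on \eqref{eq:formula} by the duals of the corestriction maps between stabilizers. In degree $\dim K_x$, these are isomorphisms of one-dimensional spaces. In lower degrees they are dual to restrictions in positive degree, so they are eventually zero.
\end{proof}

\begin{cor}\label{cor:range}
If $\pi_iF=0$ for $i\geq t$, then $\pi_i\Phi_+(K;F)=0$ for $i\geq t-\nu$ and all $K$ as in Lemma \ref{lem:range}.
\end{cor}

\begin{proof}
For $\tau\neq\emptyset$ we have $\dim\Fl_\tau\geq j(m-j)+|\tau|-1$. Hence $d_\tau-|\tau|+1\geq j(n+2-j)$. Apply Lemma \ref{lem:range} to the graded pieces of $\Phi_+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:detect}]
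By Corollary \ref{cor:range}, we have $\pi_0\Phi_+(G;F)=0$. By \eqref{eq:cofiber}, \eqref{eq:square} and Lemma \ref{lem:ext}, the class $y$ vanishes in $\pi_0\Gamma(BG,F(\KK))$. The spectrum $F$ is a retract of $F(\KK)$, since $\Sph_{W(\KK)}$ is a completed sum of spheres, one of which is the unit. The claim follows by restriction.
\end{proof}

\subsection{A refinement for $p\leq n\leq 2p-2$}\label{sub:refined}

Let $m=p-1+s$ with $0\leq s\leq p-2$, so that $\nu=(s+3)(p-1)$. Let $\zeta$ be a primitive $p$-th root of unity. Write $L=\ZZ_p^s\oplus\ZZ_p[\zeta]$, and put $U=\Hom(\ZZ[\zeta],\ZZ^s)$. For $\phi\in U_\QQ$, define automorphisms of $V$ by
\[
u_\phi(w,z)=(w+\phi(z),z),\qquad\sigma_\phi(w,z)=(w+\phi(z),\zeta z).
\]
With $C_p=\langle\sigma_0\rangle$, these give subgroups $U\rtimes C_p\subseteq G$ and $U_\QQ\rtimes C_p\subseteq\GL(V)$, which we regard as discrete. If $\phi=v\circ(\zeta-1)$, then $\sigma_\phi=u_v\sigma_0u_v^{-1}$. In particular each $\sigma_\phi$ with $\phi\in U$ defines a homomorphism $C_p\to G$. Sums over $\phi$ will run over representatives of the $p^s$ classes in $U/U(\zeta-1)$.

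\begin{prop}\label{prop:refined}
Suppose that $\pi_iF=0$ for $i\geq(2s+3)(p-1)$. If $y\in F^0(BG_1)$ vanishes in $\pi_0\Gamma([\Omega/P],F_\cO)$, then $\sum_\phi\sigma_\phi^*y$ vanishes in $\pi_0F^{tC_p}$.
\end{prop}

Let $Y$ be a spectrum with an action of $U_\QQ\rtimes C_p$. We define a natural map
\[
\Theta_Y\colon Y^{h(U\rtimes C_p)}\longrightarrow Y^{tC_p}
\]
as follows: restrict to $\langle\sigma_\phi\rangle$, conjugate to $C_p$ using $u_v$, pass to the Tate construction, and sum over $\phi$. The additional range in Proposition \ref{prop:refined} comes from the next lemma.

\begin{lem}\label{lem:torus}
Suppose that the action on $Y$ is inflated from $C_p$, and that $\pi_iY=0$ for $i\geq s(p-1)$. Then $\Theta_Y$ vanishes on $\pi_0$.
\end{lem}

\begin{proof}
Let $\mathbb{T}=U_{\mathbb R}/U$, a torus of dimension $s(p-1)$ with an action of $C_p$. Then $Y^{h(U\rtimes C_p)}=\map(\mathbb{T}_+,Y)^{hC_p}$. The fixed points of $\mathbb{T}$ are the classes of the elements $v$ above, and $\Theta_Y$ is the sum of the restrictions to these points.

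The invariant framing of $\mathbb{T}$ gives an equivariant Pontryagin--Thom map $S^{U_{\mathbb R}}\to\Sigma^\infty \mathbb{T}_+$. On geometric fixed points, the composite $S^0\to S^{U_{\mathbb R}}\to\Sigma^\infty \mathbb{T}_+$ is the sum of the fixed points of $\mathbb{T}$. So the composite differs from that sum by a transfer, and transfers vanish in the Tate construction. Hence $\Theta_Y$ factors through $(S^{-U_{\mathbb R}}\otimes Y)^{hC_p}$. The homotopy groups of this spectrum lie in negative degrees.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:refined}]
Put $\Psi_+=\colim_{K\supseteq\mu}\Phi_+(K;F)$. The discrete group $\GL(V)$ acts on $\Psi_+$. By Lemma \ref{lem:ext}, there is an equivariant map $\Psi_+\to\Psi_\emptyset(F)\simeq F(\KK)$, where the target has the trivial action. The class $y$ lifts to $\pi_0\Phi_+(G;F)$, and hence to a class $\tilde y\in\pi_0\Psi_+^{h(U\rtimes C_p)}$. Since $\Theta$ is natural and $F$ is a retract of $F(\KK)$, it suffices to prove that $\Theta(\tilde y)=0$. We do so by localizing $\Psi_+$ at a point of a Grassmannian.

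By Lemma \ref{lem:range}(1), only the sets $\tau$ with $\max\tau=p-1$ contribute to $\Psi_+$. So $\Psi_+$ is the total cofiber of the cube formed by these $\Psi_\tau(F)$. For such $\tau$, the direction of the smallest member of a flag defines compatible maps
\[
X_\tau\smallsetminus\partial X_\tau\longrightarrow\Gr:=\Fl_{\{p-1\}} .
\]
The object $Q_\tau$ is the cohomology of the extension by zero from $X_\tau\smallsetminus\partial X_\tau$. So a partition of $\Gr$ into compact open sets $O$ splits all the $Q_\tau$, equivariantly for $V\rtimes K$ with $K$ small. It therefore splits $\Psi_+$ into summands $\Psi_+(O)$.

Let $W=\QQ_p^s\in\Gr$, and put $\Psi_W=\colim_{O\ni W}\Psi_+(O)$. The group $U_\QQ\rtimes C_p$ fixes $W$, so the map $\Psi_+\to\Psi_W$ is equivariant for this group. We check three properties.

\emph{(a) The map $\Psi_+^{tC_p}\to\Psi_W^{tC_p}$ is an equivalence.} The representation $\QQ_p(\zeta)$ is irreducible of dimension $p-1>s$. So $W$ is the only fixed point of $C_p$ on $\Gr$. If $O$ is a $C_p$-stable compact open neighborhood of $W$, then its complement is a free profinite $C_p$-set, and $\Psi_+(\Gr\smallsetminus O)$ is induced. The fiber of $\Psi_+\to\Psi_W$ is thus a filtered colimit of induced spectra that are uniformly bounded above. The Tate construction commutes with such colimits.

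\emph{(b) The action on $\Psi_W$ is inflated from $C_p$.} By Lemma \ref{lem:range}(3), $\Psi_W$ has a finite equivariant filtration by Eilenberg--MacLane spectra. Each of these is given by the sections of a sheaf of $\KK$-lines on a space of flags with smallest member $W$. An element $u\in U_\QQ$ fixes each such flag, so it acts on the corresponding line by a scalar. A generator of the line is fixed by an open subgroup of $\GL(V)$, hence by $u^{p^a}$ for large $a$. Since $\KK$ has characteristic $p$, the scalar is $1$. The group $U_\QQ$ has the mod $p$ homology of a point. So $\Psi_W\to(\Psi_W)_{hU_\QQ}$ is an equivalence, which proves (b).

\emph{(c) We have $\pi_i\Psi_W=0$ for $i\geq s(p-1)$.} This follows from Corollary \ref{cor:range}, since $(2s+3)(p-1)-\nu=s(p-1)$.

By (b), (c) and Lemma \ref{lem:torus}, the image of $\Theta(\tilde y)$ in $\pi_0\Psi_W^{tC_p}$ is zero. By (a), we get $\Theta(\tilde y)=0$.
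\end{proof}

\section{Computations in the $K(n)$-local sphere}\label{sec:comp}

We now assemble the proof of Theorem \ref{thm:main}. The case $n=1$ is contained in \cite[Theorem A]{CY}, so we assume that $n\geq2$.

\subsection{Heights below $p$}

\begin{proof}[Proof of Theorem \ref{thm:main} for $n<p$]
By Proposition \ref{prop:divisible}, we may write $|BC_{p^r}|=p^{rm}w$. The ring $E_0$ is torsion-free, so Example \ref{ex:E} shows that $w$ maps to $1\in E_0$. By Lemma \ref{lem:exponent}, we have $p^m(w-1)=0$. Hence $|BC_{p^r}|=p^{rm}$. Cardinalities are multiplicative in products, which gives the formula for all $M$.
\end{proof}

\begin{cor}
Let $p$ be odd and $n<p$. Let $\Gamma$ be a group obtained from finite abelian $p$-groups by forming products and wreath products with $C_p$. Then $|B\Gamma|\in\pi_0\SK$ is an integer.
\end{cor}

\begin{proof}
By \cite[Theorem 4.2.12]{CSY1}, the cardinality of $(A^p)_{hC_p}$ depends only on $|A|$. If $|A|$ is a positive integer $N$, we may replace $A$ by a set with $N$ elements. The result is $N|BC_p|+(N^p-N)/p$.
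\end{proof}

\subsection{Heights at least $p$}

We first record how fixed points are detected. For $d\geq0$ and $N\geq1$, put
\[
F_{d,N}=\tau_{\leq2d}(ku/p^N).
\]

\begin{lem}\label{lem:marks}
Let $X$ be a finite $C_p$-set such that $|X^{C_p}|$ has $p$-adic valuation $c<N$. Then the class of $X$ in $\pi_0F_{(p-1)c,N}^{tC_p}$ is nonzero.
\end{lem}

\begin{proof}
Let $\beta$ be the Bott class. The multiplicative formal group law gives
\[
\pi_*ku^{tC_p}=\ZZ[\beta]((t))/[p](t)\cong\ZZ_p[\zeta][t^{\pm1}],\qquad\zeta=1+\beta t .
\]
The spectrum $F_{d,N}$ is the cofiber of $\beta^{d+1}$ on $ku/p^N$. So the ring $\ZZ_p[\zeta]/(p^N,(\zeta-1)^{d+1})$ injects into $\pi_0F_{d,N}^{tC_p}$. Free orbits are transfers, so the class of $X$ is the integer $|X^{C_p}|$. This integer has $(\zeta-1)$-adic valuation $(p-1)c$.
\end{proof}

\begin{lem}\label{lem:dies}
If $p^a\xi_n=0$, then $p^a[L/p]$ vanishes in $\pi_0\Gamma([\Omega/P],F_\cO)$ for $F=F_{d,a+m}$ and every $d$.
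\end{lem}

\begin{proof}
We have $p^a|BC_p|=p^{a+m}$. By Theorem \ref{thm:char}, the class $p^a[L/p]$ is divisible by $p^{a+m}$ in $\pi_0\Gamma([\Omega/P],KU_\cO)$. This group equals $\pi_0\Gamma([\Omega/P],ku_\cO)$, because $\Omega^\infty$ commutes with limits. Now reduce modulo $p^{a+m}$ and truncate.
\end{proof}

\begin{prop}\label{prop:criterion}
Let $\sigma\in G$ have order $p$, and suppose that it fixes exactly $p^b$ elements of $L/p$, with $b<m$. If $a\geq0$ and $2(p-1)(a+b)<\nu$, then $p^a\xi_n\neq0$.
\end{prop}

\begin{proof}
Suppose that $p^a\xi_n=0$, and let $F=F_{(p-1)(a+b),\,a+m}$. By Lemma \ref{lem:dies} and Theorem \ref{thm:detect}, the class $p^a[L/p]$ vanishes in $F^0(B\langle\sigma\rangle)$. This contradicts Lemma \ref{lem:marks}.
\end{proof}

We will build $\sigma$ from the $C_p$-lattices $\ZZ_p$, $\ZZ_p[\zeta]$ and $\ZZ_p[C_p]$, of ranks $1$, $p-1$ and $p$. Each is a single Jordan block modulo $p$, so $b$ is the number of summands used.

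\begin{proof}[Proof of Theorem \ref{thm:main} for $n\geq p$]
We show that $\xi_n\neq0$ in three cases.

\textbf{Case 1: $p$ odd and $n\leq2p-2$.} We use the notation of \S\ref{sub:refined}. An element $(w,z)\in L/p$ is fixed by $\sigma_\phi$ exactly when $z$ is a multiple of $(\zeta-1)^{p-2}$ and $\phi(z)=0$. Evaluation at $(\zeta-1)^{p-2}$ is an isomorphism $U/U(\zeta-1)\cong\FF_p^s$. So $\sigma_\phi$ has $p^{s+1}$ fixed points for the zero class, and $p^s$ fixed points for each other class. The $C_p$-set $\coprod_\phi\sigma_\phi^*(L/p)$ therefore has
\[
p^{s+1}+(p^s-1)p^s
\]
fixed points. This number has valuation $c=\max(s,1)$. Note that $c<m$ and $2c<2s+3$.

Let $F=F_{(p-1)c,m}$. By Lemma \ref{lem:marks}, the class $\sum_\phi\sigma_\phi^*[L/p]$ is nonzero in $\pi_0F^{tC_p}$. By Proposition \ref{prop:refined} and Lemma \ref{lem:dies}, we get $\xi_n\neq0$.

\textbf{Case 2: $p$ odd and $n\geq2p-1$.} Write $m=r(p-1)+s$ with $r\geq2$ and $0\leq s\leq p-2$. The function $j(n+2-j)$ is concave, so
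\[
\frac{\nu}{p-1}=\min\big\{(r-1)(p-1)+s+3,\ \ r(s+3)\big\}.
\]
If $s\leq r$, take $L=\ZZ_p[C_p]^s\oplus\ZZ_p[\zeta]^{r-s}$. If $s>r$, take $L=\ZZ_p[C_p]^r\oplus\ZZ_p^{s-r}$. In both cases $b=\max(r,s)<m$. Since $r\geq2$ and $p-1\geq\max(2,s+1)$, both terms of the minimum exceed $2r$ and $2s$. So Proposition \ref{prop:criterion} applies with $a=0$.

\textbf{Case 3: $p=2$ and $n\geq3$.} Here $\nu=m+2$. Take $L$ to be a sum of copies of $\ZZ_2[C_2]$ and at most one copy of $\ZZ_2$. Then $b=\lceil m/2\rceil<m$ and $2b<m+2$. So Proposition \ref{prop:criterion} applies with $a=0$.
\end{proof}

\begin{rem}
For $p=n=2$, the group $G$ acts trivially on $L/2$, so Theorem \ref{thm:char} gives no obstruction. This is why that case is missing from Theorem \ref{thm:main}.
\end{rem}

\subsection{The order of $\xi_n$}

\begin{proof}[Proof of Theorem \ref{thm:order}]
The hypothesis on $a$ forces $m\geq2p^2$. Take $L$ to be a sum of copies of $\ZZ_p[C_p]$ and fewer than $p$ copies of $\ZZ_p$. Then $b\leq m/p+p$, so $b<m$ and $a+b\leq 3m/(2p)$.

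For $p=3$, we have $\nu\geq2m+2>4(a+b)$. For $p\geq5$, we use that $j(m+3-j)\geq3m$ for $3\leq j\leq m$. This gives $\nu\geq3m>2(p-1)(a+b)$. In both cases Proposition \ref{prop:criterion} applies.
\end{proof}

\begin{thebibliography}{BMCSY}

\bibitem[BLL+]{BLL} I.~Bobkova, A.~Lachmann, A.~Li, A.~Lima, V.~Stojanoska, and A.~Y.~Zhang. Bounding the $K(p-1)$-local exotic Picard group at $p>3$. arXiv:2403.15572.

\bibitem[BM]{BM} S.~Ben-Moshe. Higher semiadditivity in transchromatic homotopy theory. arXiv:2411.00968.

\bibitem[BMCSY]{BMCSY} S.~Ben-Moshe, S.~Carmeli, T.~M.~Schlank, and L.~Yanovski. Chromatic cardinalities via redshift. arXiv:2310.00275.

\bibitem[BMR+]{BMR} T.~Barthel, L.~Mann, R.~Ray, T.~M.~Schlank, A.~Senger, J.~Weinstein, and X.~Zhou. On the chromatic splitting conjecture in coheight $1$. arXiv:2611.27879.

\bibitem[BSSW]{BSSW} T.~Barthel, T.~M.~Schlank, N.~Stapleton, and J.~Weinstein. On the rationalization of the $K(n)$-local sphere. arXiv:2402.00960.

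\bibitem[CDHN]{CDHN} P.~Colmez, G.~Dospinescu, J.~Hauseux, and W.~Nizio\l. $p$-adic \'etale cohomology of period domains. \emph{Math. Ann.} 381, 2021.

\bibitem[CS]{CS} A.~Caraiani and P.~Scholze. On the generic part of the cohomology of compact unitary Shimura varieties. \emph{Ann. of Math.} 186, 2017.

\bibitem[CSY1]{CSY1} S.~Carmeli, T.~M.~Schlank, and L.~Yanovski. Ambidexterity in chromatic homotopy theory. arXiv:1811.02057.

\bibitem[CSY2]{CSY2} S.~Carmeli, T.~M.~Schlank, and L.~Yanovski. Ambidexterity and height. arXiv:2007.13089.

\bibitem[CY]{CY} S.~Carmeli and A.~Yuan. Higher semiadditive Grothendieck-Witt theory and the $K(1)$-local sphere. arXiv:2109.12233.

\bibitem[DH]{DH} E.~S.~Devinatz and M.~J.~Hopkins. Homotopy fixed point spectra for closed subgroups of the Morava stabilizer groups. \emph{Topology} 43, 2004.

\bibitem[Dri]{Dri} V.~G.~Drinfeld. Elliptic modules. \emph{Mat. Sb.} 94, 1974.

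\bibitem[FS]{FS} L.~Fargues and P.~Scholze. Geometrization of the local Langlands correspondence. arXiv:2102.13459.

\bibitem[GHMR]{GHMR} P.~Goerss, H.-W.~Henn, M.~Mahowald, and C.~Rezk. On Hopkins' Picard groups for the prime $3$ and chromatic level $2$. \emph{J. Topol.} 8, 2015.

\bibitem[Har]{Har} Y.~Harpaz. Ambidexterity and the universality of finite spans. \emph{Proc. Lond. Math. Soc.} 121, 2020.

\bibitem[HL]{HL} M.~Hopkins and J.~Lurie. Ambidexterity in $K(n)$-local stable homotopy theory. Preprint, 2013.

\bibitem[HS]{HS} M.~Hovey and N.~P.~Strickland. Morava $K$-theories and localisation. \emph{Mem. Amer. Math. Soc.} 139, 1999.

\bibitem[K\"un]{Kun} K.~K\"unnemann. On the Chow motive of an abelian scheme. In \emph{Motives}, Proc. Sympos. Pure Math. 55, 1994.

\bibitem[Lau]{Lau} E.~Lau. Smoothness of the truncated display functor. \emph{J. Amer. Math. Soc.} 26, 2013.

\bibitem[Li]{Li} Y.~Li. Cardinalities in height 1. arXiv:2505.09150.

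\bibitem[Lur]{Lur} J.~Lurie. Elliptic cohomology II: Orientations. Preprint, 2018.

\bibitem[Orl]{Orl} S.~Orlik. The cohomology of period domains for reductive groups over local fields. \emph{Invent. Math.} 162, 2005.

\bibitem[Rag]{Rag} S.~Ragimov. Higher semiadditive character theory. arXiv:2607.07431.

\bibitem[Sch1]{Sch1} P.~Scholze. $p$-adic Hodge theory for rigid-analytic varieties. \emph{Forum Math. Pi} 1, 2013.

\bibitem[Sch2]{Sch2} P.~Scholze. \'Etale cohomology of diamonds. arXiv:1709.07343.

\bibitem[Ser]{Ser} J.-P.~Serre. \emph{Galois cohomology}. Springer, 1997.

\bibitem[Sta]{Sta} N.~Stapleton. Transchromatic generalized character maps. \emph{Algebr. Geom. Topol.} 13, 2013.

\bibitem[Str]{Str} N.~P.~Strickland. $K(n)$-local duality for finite groups and groupoids. \emph{Topology} 39, 2000.

\bibitem[Sym]{Sym} P.~Symonds. The Tate--Farrell cohomology of the Morava stabilizer group $S_{p-1}$ with coefficients in $E_{p-1}$. \emph{Contemp. Math.} 346, 2004.

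\bibitem[Tat]{Tate} J.~Tate. $p$-divisible groups. In \emph{Proc. Conf. Local Fields (Driebergen, 1966)}. Springer, 1967.

\bibitem[Wei]{Wei} J.~Weinstein. Semistable models for modular curves of arbitrary level. \emph{Invent. Math.} 205, 2016.

\end{thebibliography}

\end{document}
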